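\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{From tropical curves to special Lagrangians\\ in compact Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed embedded special Lagrangians for the Ricci-flat metric on Calabi--Yau hypersurfaces in $\mathbb{P}^{n+1}$ near the large complex structure limit. They collapse onto any prescribed compact locally planar tropical curve in the smooth part of the SYZ base, provided no four-valent vertex disconnects it. Over a trivalent curve with unit weights, we show that the tropical Lagrangians are Hamiltonian isotopic to special Lagrangians, as the Thomas--Yau conjecture predicts. On quintic threefolds we obtain towers of special Lagrangian graph manifolds whose periods grow like the mirror map.
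\end{abstract}

\section{Introduction}

A real $n$-dimensional submanifold of a Calabi--Yau $n$-fold $(X,\omega,\Omega)$ is special Lagrangian of phase $\hat\theta$ when both $\omega$ and $\im(e^{-\ii\hat\theta}\Omega)$ vanish on it \cite{HL}. According to Strominger--Yau--Zaslow \cite{SYZ}, near a large complex structure limit $X$ is fibred by special Lagrangian tori over a singular affine manifold $B$, and these tori are mirror to points. The objects mirror to \emph{curves} should be special Lagrangians lying over thin neighbourhoods of tropical curves in $B$. The tori are now known to fill most of the volume in every polarised maximal degeneration \cite{Li26a,BL}. Special Lagrangians of the second kind were constructed by Chiu, Li and Lin \cite{CLL} in the flat model $T^*\TT^n$, and they raised the problem of finding them in compact Calabi--Yau manifolds.

We do this for the Ricci-flat metrics on the hypersurfaces
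\[
X_t=\{Z_0Z_1\cdots Z_{n+1}+tP(Z)=0\}\subset\mathbb{P}^{n+1},\qquad n\ge2,\quad T:=-\log|t|\to+\infty,
\]
polarised by $\mathcal O(1)$. Here $P$ has degree $n+2$, and its restriction to each intersection of coordinate hyperplanes is nonzero with smooth zero locus. Both a generic $P$ and the Fermat polynomial qualify. With $I=\{0,\dots,n+1\}$, the base is the sphere
\[
B=\{y\in\R^I:\ \textstyle\sum y_k=1,\ \min y_k=0\}.
\]
Its smooth part $B^\circ$, whose complement has codimension two, is the union of the open sets
\[
B^i=\{y\in B: y_i>y_k\ \forall k\ne i\},\qquad B_j=\{y\in B: y_k>0\ \forall k\neq j\}.
\]
For $i\neq j$, the functions $(y_k-y_j)_{k\ne i,j}$ are integral affine coordinates on $B^i\cup B_j$. Over a neighbourhood of any compact graph in $B^\circ$, an open part of $X_t$ carries a Lagrangian torus fibration $\pi_t$, whose fibres $\TT^n$ are special up to an error smaller than every power of $1/T$ (Prop.~\ref{prop:semiflat}). Our main result is as follows.

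\begin{thm}\label{thm:tropical}
Let $\Gamma\subset B^\circ$ be a compact locally planar tropical curve with arbitrary weights (Def.~\ref{def:tropical}), and suppose that no four-valent vertex disconnects $\Gamma$. Fix $K>0$. For all sufficiently small $t\ne0$ and all integers $|k|\le KT$, there is a closed connected embedded special Lagrangian $L_{t,k}\subset X_t$ for the Ricci-flat metric, such that:
\begin{enumerate}
\item the Hausdorff distance from $\pi_t(L_{t,k})$ to $\Gamma$ is $O(1/T)$;
\item $[L_{t,k}]=[L_{t,0}]+k[\TT^n]$ in $H_n(X_t,\Z)$;
\item with $\ell(\Gamma)>0$ the weighted length defined in \eqref{eq:length},
\[
\frac{\int_{L_{t,k}}\Omega_t}{\int_{\TT^n}\Omega_t}=k+\frac{\ii}{2\pi}\,\ell(\Gamma)\,T+o(T).
\]
\end{enumerate}
In particular, every $\hat\theta\in(0,\pi)$ is a limit of their phases, measured relative to the fibres.
\end{thm}

Lagrangians over tropical curves were introduced by Mikhalkin \cite{Mi} and Matessi \cite{Ma}, and were built inside mirror quintics by Mak--Ruddat \cite{MR}. Over a trivalent curve with unit weights they should be mirror to line bundles on a smooth curve. Such sheaves are stable, so the Thomas--Yau conjecture \cite{TY} suggests that each of these Hamiltonian isotopy classes has a special representative. We prove this.

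\begin{thm}\label{thm:TY}
Suppose moreover that $\Gamma$ is trivalent with unit weights. For all sufficiently small $t\neq0$, every tropical Lagrangian over $\Gamma$ of degree $|d|\le KT$ (Def.~\ref{def:lift}) is Hamiltonian isotopic in $X_t$ to an embedded special Lagrangian.
\end{thm}

Such curves exist in every dimension (Prop.~\ref{prop:example}). For $n=3$ we obtain:

\begin{cor}\label{cor:quintic}
Fix an integer $w\geq1$ and $K>0$. For small $t\ne0$ and all $|k|\le KT$, the Ricci-flat quintic $X_t$ contains a connected embedded special Lagrangian with $b_1\ge15w-9$ and normalised period
\[
k+\frac{w}{2\pi\ii}\log |t|^5+o(T).
\]
For $w=1$ it is a graph manifold made of ten copies of $(\text{pair of pants})\times S^1$.
\end{cor}

The closest earlier work is \cite{CLL}. We take from it the vertex models, the requirement that they be centred, and the phase balancing condition. Li \cite{Li26b} studies adiabatic limits of calibrated submanifolds, and discusses the picture of edges and vertices in a semi-flat background. Known closed special Lagrangians in compact Ricci-flat threefolds include real loci \cite{Br}, vanishing spheres \cite{HS}, SYZ fibres \cite{Li22}, and the examples of Chiu--Lin \cite{CL} in K3-fibred threefolds. We know of no earlier construction over tropical curves with vertices for a compact Ricci-flat metric of holonomy $SU(n)$, $n\geq3$. Our information about the metric comes from \cite{Li25,HJMM,AH,AHJMM}, and is stated in Thm.~\ref{thm:input}.

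Three difficulties are absent from the flat noncompact case. There are no unbounded edges to absorb the phase constraints, so $\hat\theta$ is quantised. The Hessian metric on the base is not constant, so the gluing error is no longer exponentially small. It has size $1/T$, on a manifold of diameter comparable to $T$. Finally, the Ricci-flat potentials are only known to converge without a rate.

Some questions remain open. We do not treat non-planar vertices, or curves that end on the discriminant as in \cite{MR}. The gluing theorem itself, Thm.~\ref{thm:main}, applies to any family with a semi-flat region. To use it for a general maximal degeneration, one would have to find such a region containing a compact tropical curve.

\begin{rmk}
The number $\frac{1}{2\pi\ii}\log t^5$ is the leading term of the mirror map of the quintic. That tropical $1$-cycles carry such logarithmic periods is known from Ruddat--Siebert \cite{RS}. Towers of classes $[L]+k[\TT^3]$ are the mirrors of D2--D0 charges, and Grimm--Palti--Valenzuela \cite{GPV} argued on physical grounds that they support a growing number of BPS states near the limit. Cor.~\ref{cor:quintic} gives calibrated cycles in such towers.
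\end{rmk}

We now outline the proof. Section~\ref{sec:local} adapts the edge and vertex models to a Hessian metric. Section~\ref{sec:approx} solves the phase constraints on a compact graph and builds the approximate solution. Section~\ref{sec:perturb} perturbs it. The key point there is that the nonlinear term is a divergence, so adding an $H^{-1}$ norm to the H\"older norm gives estimates independent of the diameter. Unlike the perturbation in \cite{CLL}, ours is Hamiltonian, and Thm.~\ref{thm:TY} then follows from a flux computation. Section~\ref{sec:hyper} shows that the Ricci-flat metrics are extremely close to semi-flat ones with a $t$-dependent Hessian metric but a \emph{fixed} affine structure, and constructs the curves for Cor.~\ref{cor:quintic}.

\section{Local models}\label{sec:local}

\subsection{Semi-flat structures}

Let $U$ be an oriented integral affine $n$-manifold with a Hessian metric $g$, so that locally $g=D^2u$. Put $\TT^n=(\R/2\pi\Z)^n$. A \emph{semi-flat model at scale $T$} is a torus bundle $\pi:M\to U$ with local coordinates $(y,\theta)$ whose transition maps are
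\begin{equation}\label{eq:transition}
y'=Ay+m,\qquad \theta'=(A^{\top})^{-1}\theta+b,
\end{equation}
with $A\in SL(n,\Z)$, $m\in\R^n$ and $b\in\TT^n$ locally constant. We set $\mu=Ty$ and
\[
\omega=\sum_j d\theta_j\wedge d\mu_j,\qquad \Omega_g=\bigwedge_{j=1}^n\Big(d\theta_j+\ii\sum_k g_{jk}(y)\,d\mu_k\Big).
\]
Estimates on $M$ refer to the coordinates $(\mu,\theta)$, and are understood to hold for each derivative as well.

\begin{Def}\label{def:semiflat}
Let $(X_t,\omega_t,\Omega_t)$ be Calabi--Yau manifolds, meaning that $\omega_t^n$ is a constant multiple of $\Omega_t\wedge\overline\Omega_t$, and let $T=T(t)\to\infty$. The family is \emph{asymptotically semi-flat over $(U,g)$} if there are Hessian metrics $g_t\to g$ in $C^\infty$, semi-flat models $M_t\to U$ at scale $T$, and open embeddings $\iota_t:M_t\to X_t$ with
\[
\iota_t^*\omega_t=\omega,\qquad \iota_t^*\Omega_t=\Omega_{g_t}+O(T^{-2}).
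\]
We identify $M_t$ with its image and write $\pi_t$ for its projection.
\end{Def}

No rate is required for $g_t\to g$, and the translations $b$ may depend arbitrarily on $t$. In the rest of this section and in Section~\ref{sec:approx} we write $g$ for $g_t$. All constants are uniform in $t$, and in $\hat\theta$ within a compact subset of $(0,\pi)$.

\subsection{Tropical curve}

\begin{Def}\label{def:tropical}
A \emph{compact tropical curve} is a finite connected graph $\Gamma$ embedded in $U$, with the following properties. Each edge $e$ is an affine segment of rational direction joining two distinct vertices, and has a weight $w_e\in\Z_{>0}$. At each vertex, the outgoing primitive directions $f_e$ satisfy $\sum w_ef_e=0$. The curve is \emph{locally planar} if these directions span a $2$-plane at every vertex.
\end{Def}

We parametrise $e$ by $s\in[0,l_e]$ with velocity $f_e$, and put
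\begin{equation}\label{eq:length}
\ell_t=\sum_e w_e\int_0^{l_e}g_t(f_e,f_e)\,ds,\qquad \ell(\Gamma)=\lim_{T\to\infty}\ell_t>0 .
\end{equation}
Let $G$ be the graph obtained by replacing each edge $e$ with $w_e$ parallel \emph{strands}. An end $h$ of a strand is called a \emph{flag}, and $f_h$ denotes its outgoing direction. Let $N_v$ be the number of flags at the vertex $v$.

\subsection{Edge model}

Along an edge with direction $f$, the function $\langle f,\theta\rangle$ is well defined in $\R/2\pi\Z$ up to an additive constant. For any smooth function $\vartheta$, the cylinder
\begin{equation}\label{eq:cylinder}
\{y\in e,\ \langle f,\theta\rangle=\vartheta(s)\}\cong[0,l_e]\times\TT^{n-1}
\end{equation}
is Lagrangian. In coordinates with $f=(1,0,\dots,0)$, the form $\Omega_g$ restricts to
\[
\big(\vartheta'+\ii\,T g(f,f)\big)\,ds\wedge d\theta_2\wedge\dots\wedge d\theta_n .
\]
Hence the cylinder is special of phase $\hat\theta$ exactly when
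\begin{equation}\label{eq:edge}
\vartheta'=T\cot\hat\theta\; g(f,f).
\end{equation}

\subsection{Vertex model}\label{sec:vertex}

Fix small disjoint closed balls $U_v$ about the vertices, meeting $\Gamma$ only in initial segments of the adjacent edges. Over $U_v$ choose coordinates in which $v=0$ and these edges lie in the $(y_1,y_2)$-plane. Given a smooth function $\gamma$ on $U_v$ and a number $\lambda>0$, put
\[
\psi=\theta-\nabla\gamma(y),\qquad z_1=e^{-\lambda\mu_2+\ii\psi_1},\qquad z_2=e^{\lambda\mu_1+\ii\psi_2}.
\]
These formulas are equivariant under $SL(2,\Z)$, and $\omega=\sum d\psi_j\wedge d\mu_j$. On the set $\mu_3=\dots=\mu_n=0$ we have
\begin{equation}\label{eq:HK}
d\log z_1\wedge d\log z_2=\lambda^2d\mu_1\wedge d\mu_2-d\psi_1\wedge d\psi_2+\ii\,\lambda\,\omega .
\end{equation}
Thus a smooth curve $\{p=0\}\subset(\C^*)^2$ defines a Lagrangian
\[
L_v=\{\mu_3=\dots=\mu_n=0,\ p(z_1,z_2)=0\}.
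\]

Let $\Delta_v$ be the lattice polygon whose sides, read clockwise, are the vectors $w_ef_e$. A Laurent polynomial $p$ with Newton polygon $\Delta_v$ is \emph{centred with phases} $\tau_h\in\R/2\pi\Z$ if its part on each side $e$ is a monomial times
\[
\prod_{h\text{ along }e}\big(z^{f_e}-e^{\ii\tau_h}\big).
\]
Comparing corner coefficients around the polygon shows that such a $p$ exists if and only if the phases are \emph{balanced}:
\begin{equation}\label{eq:balance}
\sum_{h\text{ at }v}\tau_h=N_v\pi \pmod{2\pi}.
\end{equation}
It is then unique up to scale and the choice of interior coefficients. We call $p$ \emph{nondegenerate} if the phases on each side are distinct, and $p$ and $dp$ have no common zero in $(\C^*)^2$. In that case the closure of $\{p=0\}$ in the toric surface of $\Delta_v$ is smooth, misses the fixed points, and is transverse to the boundary. So nondegeneracy is an open condition.

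\begin{lem}\label{lem:ends}
Let $p$ be centred and nondegenerate. Then $\{p=0\}$ is connected and has one end for each flag $h$ at $v$. In coordinates with $f_h=(1,0)$, this end is given for large $\mu_1$ by
\[
\mu_2=\frac{\partial H}{\partial\psi_2},\qquad \psi_1=\tau_h-\frac{\partial H}{\partial\mu_1},\qquad H(\mu_1,\psi_2)=O(e^{-\lambda\mu_1}).
\]
The estimates are uniform for $(p,\lambda)$ in a compact set.
\end{lem}

\begin{proof}
The closure of the curve is a smooth ample divisor, hence connected. Its boundary points are the roots on the sides. When $f_h=(1,0)$, the relevant side is the top of $\Delta_v$. By the implicit function theorem, along the end $\log z_1-\ii\tau_h$ is a holomorphic function of $1/z_2$ that vanishes at $0$. The closed form $\mu_2\,d\psi_2-(\psi_1-\tau_h)\,d\mu_1$ is therefore $O(e^{-\lambda\mu_1})$. Its period must vanish, and we take $H$ to be its decaying primitive.
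\end{proof}

We \emph{truncate} $L_v$ by replacing each $H$ with $\chi(\mu_1-\delta T)H$. Here $\chi$ equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and $\delta>0$ is fixed so small that the change takes place well inside $U_v$. For large $T$ the result is an embedded Lagrangian. Near $\partial U_v$ it consists of the cylinders \eqref{eq:cylinder} with
\begin{equation}\label{eq:ends}
\vartheta=\tau_h+\partial_{f_h}\gamma .
\end{equation}

Now write $g=D^2u$ on $U_v$ with $\nabla u(v)=0$, and let $\mathcal D=g_{11}g_{22}-g_{12}^2$. The \emph{special choice} of $\gamma$ and $\lambda$ is
\begin{equation}\label{eq:special}
\gamma=T\cot\hat\theta\;u,\qquad \lambda=\sqrt{\mathcal D(v)}\big/\sin\hat\theta .
\end{equation}
With this choice the cylinders \eqref{eq:ends} solve \eqref{eq:edge} exactly, and the coordinate change $(\mu,\theta)\mapsto(\mu,\psi)$ has uniformly bounded derivatives.

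\begin{lem}\label{lem:vertexerror}
With the special choice, $\im(e^{-\ii\hat\theta}\Omega_g)=O(T^{-1}e^{-c|\mu|})$ on the truncated model, for some $c>0$.
\end{lem}

\begin{proof}
The factors of $\Omega_g$ are $d\psi_j+(e^{\ii\hat\theta}/\sin\hat\theta)\sum_k g_{jk}d\mu_k$. The model is the product of $\TT^{n-2}$ with a surface in the variables $\mu_1,\mu_2,\psi_1,\psi_2$. On it we therefore have
\[
\im(e^{-\ii\hat\theta}\Omega_g)=\Big(\frac{\mathcal D(y)}{\sin\hat\theta}\,d\mu_1\wedge d\mu_2-\sin\hat\theta\,d\psi_1\wedge d\psi_2\Big)\wedge d\psi_3\wedge\dots\wedge d\psi_n .
\]
Where $\chi=1$, equation \eqref{eq:HK} reduces the bracket to
\[
\frac{\mathcal D(y)-\mathcal D(v)}{\sin\hat\theta}\,d\mu_1\wedge d\mu_2 .
\]
The coefficient is $O((1+|\mu|)/T)$, and $d\mu_1\wedge d\mu_2$ decays exponentially along the ends by Lemma~\ref{lem:ends}. In the cutoff region both terms of the bracket are $O(e^{-\lambda\delta T})$, and beyond it they vanish.
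\end{proof}

Call balanced phases \emph{regular} if they are the phases of some nondegenerate $p$. This is an open condition. Call $v$ a \emph{crossing} if $\Delta_v$ is a parallelogram of area one.

\begin{lem}\label{lem:regular}
At a crossing, balanced phases are regular if and only if $\tau_h+\tau_{h^*}\ne0$ for opposite flags $h,h^*$. At any other vertex, regular phases are dense among the balanced phases with any prescribed sum along each side.
\end{lem}

\begin{proof}
At a crossing we may take $p=a_0+a_1z_1+a_2z_2+a_3z_1z_2$. This is degenerate exactly when $a_0a_3=a_1a_2$, that is, when $\tau_h+\tau_{h^*}=0$.

In general, prescribing the side sums amounts to fixing the corner coefficients of $p$. A polygon whose only lattice points are its corners is a unimodular triangle or parallelogram, and in the triangle case $p$ is always nondegenerate. So suppose that $\Delta_v$ has another lattice point $m$. If only the coefficient of $z^m$ varies, the curves $\{p=0\}$ are the level sets of one Laurent polynomial, and all but finitely many of them are regular level sets. Hence the polynomials with a singular zero lie in a proper subvariety of the space of polynomials with the given corners. So do those with a repeated root on a side.

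This space is the image of $\mathcal R\times\C^q$. Here $\mathcal R\cong\prod_e(\C^*)^{w_e-1}$ parametrises the roots with prescribed product on each side, and $\C^q$ parametrises the interior coefficients. For suitable interior coefficients, the bad roots lie in a proper subvariety of $\mathcal R$. Such a subvariety is nowhere dense in the compact torus where all roots have modulus one.
\end{proof}

\section{Approximate special Lagrangian}\label{sec:approx}

\subsection{Matching data and approximate special Lagrangian}

Consider a strand over $e$, with flags $h$ at $v$ and $h'$ at $v'$. Continue $\langle f_h,\theta\rangle$ along $e$ from the chart at $v$. In the chart at $v'$ it becomes $b_e-\langle f_{h'},\theta'\rangle$, for a constant $b_e\in\R/2\pi\Z$ depending on $t$. By \eqref{eq:edge}, the special cylinders with phases $\tau_h$ and $\tau_{h'}$ coincide if and only if
\begin{equation}\label{eq:match}
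\tau_h+\tau_{h'}=\rho_e,\qquad \rho_e:=b_e-T\cot\hat\theta\int_0^{l_e}g(f_e,f_e)\,ds .
\end{equation}

\begin{Def}
A \emph{matching datum of phase $\hat\theta$} consists of a centred nondegenerate polynomial $p_v$ for each vertex, such that \eqref{eq:match} holds on every strand.
\end{Def}

Given a matching datum, take the truncated vertex models with the special choice \eqref{eq:special}, and join them by the special cylinders. This gives a closed connected embedded Lagrangian $L\subset M_t$. Let $r$ denote the distance in $M_t$ to the nearest fibre over a vertex.

\begin{lem}\label{lem:approx}
Suppose that the $p_v$ range over fixed compact sets of centred nondegenerate polynomials. For large $T$ the following hold uniformly.
\begin{enumerate}
\item $L$ has a tubular neighbourhood of fixed radius, and its second fundamental form is bounded with all derivatives. Moreover $\pi_t(L)$ is within Hausdorff distance $O(1/T)$ of $\Gamma$.
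\item $\im(e^{-\ii\hat\theta}\Omega_g)|_L=O(T^{-1}e^{-cr})$.
\item $\re(e^{-\ii\hat\theta}\Omega_g)$ orients $L$, and its integral is $(2\pi)^{n-1}T\ell_t/\sin\hat\theta+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the coordinates $(\mu,\psi)$, the vertex models come from a compact family of embedded submanifolds, which converge exponentially to disjoint cylinders. The cylinders have bounded slope by \eqref{eq:edge}. Two strands over the same edge have a constant phase difference, bounded away from zero. This proves (1). Statement (2) is Lemma~\ref{lem:vertexerror}. As $L$ is Lagrangian, (2) implies that the real part vanishes nowhere. Each full cylinder contributes $(2\pi)^{n-1}T\int g(f_e,f_e)\,ds/\sin\hat\theta$ to its integral, and by Lemma~\ref{lem:ends} each vertex changes the total by $O(1)$.
\end{proof}

\subsection{From tropical curves to matching data}

Since $\sum_vN_v$ is even, summing \eqref{eq:balance} and \eqref{eq:match} gives the necessary condition $\sum w_e\rho_e=0$. Write $\sum w_eb_e=2\pi\nu_t$ with $\nu_t\in[0,1)$. The condition then says that $\hat\theta=\hat\theta_k$ for some $k\in\Z$, where
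\begin{equation}\label{eq:quant}
\cot\hat\theta_k=\frac{2\pi(k+\nu_t)}{T\ell_t}.
\end{equation}
For $|k|\le KT$ these angles stay in a compact subset of $(0,\pi)$. There is no further obstruction.

\begin{prop}\label{prop:matching}
Suppose that no four-valent vertex disconnects $\Gamma$. Then there is a matching datum of phase $\hat\theta_k$ for every $t$ and $k$. The $p_v$ can be taken from compact sets of centred nondegenerate polynomials that depend only on $\Gamma$.
\end{prop}

\begin{proof}
Let $\rho$ be any point of the compact group $\{(\rho_e):\sum w_e\rho_e=0\}$. Choose a spanning tree of $G$, and solve \eqref{eq:match} arbitrarily on the strands outside it. At a leaf of the tree, \eqref{eq:balance} determines the one remaining phase, and \eqref{eq:match} then determines the phase at the other end of that strand. Remove the leaf and repeat. At the last vertex, \eqref{eq:balance} follows from $\sum w_e\rho_e=0$.

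We next make the phases regular. An element $c\in H_1(G,\R)$ is a family of real numbers $c_h$ that sum to zero on each strand and at each vertex. Adding $c_h$ to $\tau_h$ therefore preserves both equations. Let $h,h^*$ be opposite flags at a crossing $v$. Since $\Gamma\setminus\{v\}$ is connected, some simple cycle contains $h$ but not $h^*$. So $c\mapsto c_h+c_{h^*}$ is a nonzero linear function, and by Lemma~\ref{lem:regular} a generic $c$ makes all crossings regular.

Now redistribute the phases among parallel strands, preserving \eqref{eq:match} and all side sums. This does not affect the crossings, whose edges have weight one. The possible changes form a torus $\prod_e\TT^{w_e-1}$. Since every edge has two distinct ends, this torus projects onto the corresponding torus at each vertex. By Lemma~\ref{lem:regular}, a generic change makes every vertex regular.

Finally, the spanning tree procedure extends this solution continuously to nearby $\rho$, and the polynomials $p_v$ extend continuously with it. Nondegeneracy is open, so they stay nondegenerate on a compact neighbourhood of $\rho$. Finitely many such neighbourhoods cover the group.
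\end{proof}

\section{Perturbing to special Lagrangian}\label{sec:perturb}

This section proves the general form of our results.

\begin{thm}\label{thm:main}
Theorems~\ref{thm:tropical} and~\ref{thm:TY} hold for any family of Calabi--Yau manifolds that is asymptotically semi-flat over $(U,g)$, with $U$ in place of $B^\circ$.
\end{thm}

\subsection{Linear analysis}

Let $L$ be a closed connected Riemannian manifold of bounded geometry. The constants in this subsection depend only on bounds for the injectivity radius, the curvature and its derivatives. In particular, they do not depend on the diameter. Fix $\alpha\in(0,1)$. For exact $1$-forms $\beta$, and for functions $\sigma$ with $\int_L\sigma=0$, define
\begin{gather*}
\norm{\beta}_{\mathcal X}=\norm{\beta}_{C^{1,\alpha}}+\norm{\beta}_{L^2},\qquad
\norm{\sigma}_{\mathcal Y}=\norm{\sigma}_{C^{0,\alpha}}+\norm{\sigma}_{-1},\\
\norm{\sigma}_{-1}=\sup\Big\{\int_L\sigma\varphi:\ \norm{d\varphi}_{L^2}\le1\Big\}.
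\end{gather*}
Let $\mathcal X$ and $\mathcal Y$ be the resulting Banach spaces.

\begin{lem}\label{lem:inverse}
The operator $d^*:\mathcal X\to\mathcal Y$ is invertible, and its inverse has norm at most $C$.
\end{lem}

\begin{proof}
Solve $d^*d\varphi=\sigma$. Pairing with $\varphi$ gives $\norm{d\varphi}_{L^2}\le\norm{\sigma}_{-1}$. On a ball of fixed small radius, apply the interior Schauder estimate to $\varphi$ minus its average, and then the Poincar\'e inequality. This bounds $d\varphi$ in $C^{1,\alpha}$ on the concentric half ball by $C(\norm{\sigma}_{C^{0,\alpha}}+\norm{d\varphi}_{L^2})$.
\end{proof}

Cover $L$ by $N\le C\operatorname{Vol}(L)$ balls $D_a$ of a fixed small radius, such that the tripled balls $3D_a$ have bounded overlap.

\begin{lem}\label{lem:dual}
If $\int_L\sigma=0$, then $\norm{\sigma}_{-1}\le CN^{1/2}\sum_a\sup_{D_a}|\sigma|$.
\end{lem}

\begin{proof}
Let $\norm{d\varphi}_{L^2}\leq1$, and let $\varphi_a$ be the average of $\varphi$ on $D_a$. If $D_a$ meets $D_b$, the Poincar\'e inequality gives $|\varphi_a-\varphi_b|\le C\norm{d\varphi}_{L^2(3D_a)}$. Any ball is linked to $D_1$ by a chain of distinct balls, so Cauchy--Schwarz gives $|\varphi_a-\varphi_1|\le CN^{1/2}$. Hence $\int_{D_a}|\varphi-\varphi_1|\le CN^{1/2}$ for every $a$. Now use $\int\sigma\varphi=\int\sigma(\varphi-\varphi_1)$.
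\end{proof}

\subsection{Nonlinear iteration}

Let $L$ be a closed connected embedded Lagrangian in a Calabi--Yau manifold. Assume that it has a tubular neighbourhood of fixed radius, on which the ambient geometry is bounded, and that its second fundamental form is bounded with all derivatives. Scale $\Omega$ to have unit length on Lagrangian planes. Suppose that
\[
e^{-\ii\hat\theta}\Omega|_L=e^{\ii\phi}\operatorname{vol}_L,\qquad \cos\phi>0,
\]
and put $E=\sin\phi$. Integral norms are used for a similar purpose in Joyce's perturbation theorem \cite{Jo}.

\begin{prop}\label{prop:perturb}
There are $\epsilon,C>0$, depending only on these bounds, with the following property. If $\int_LE=0$ and $\norm{E}_{C^2}+\norm{E}_{-1}\le\epsilon$, then the graph of some exact $1$-form $\beta$ with $\norm{\beta}_{\mathcal X}\le C\norm{E}_{\mathcal Y}$ is a smooth embedded special Lagrangian of phase $\hat\theta$. It is Hamiltonian isotopic to $L$.
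\end{prop}

\begin{proof}
Apply Moser's argument, with the radial homotopy operator, to the normal exponential map. This gives a Weinstein neighbourhood of uniform radius with uniform derivative bounds, in which a covector $\beta$ corresponds to first order to the normal vector $J\beta^\sharp$. Let $\Theta$ be the pullback of $\im(e^{-\ii\hat\theta}\Omega)$ to the disc bundle in $T^*L$. Regarding a small $1$-form $\beta$ as a section, define $Q(\beta)$ by
\[
\beta^*\Theta=\big(E-d^*\beta+Q(\beta)\big)\operatorname{vol}_L .
\]
Since $\Theta$ is closed, Cartan's homotopy formula gives
\[
Q(\beta)\operatorname{vol}_L=dq(\beta),\qquad q(\beta)=\int_0^1(s\beta)^*(\iota_\beta\Theta)\,ds-*\beta,
\]
where $\iota_\beta$ is contraction with the vertical vector $\beta$. For $\beta\in C^{1,\alpha}$ this holds weakly, by approximation. In particular $\int_LQ(\beta)=0$.

Along the zero section, $\iota_\beta\Theta$ restricts to $\cos\phi\,{*\beta}$. Hence $q(\beta)=a(\cdot,\beta,\nabla\beta)\beta$, where $a$ is smooth with uniform bounds and $a(\cdot,0,0)=(\cos\phi-1)*$. For small $\beta,\beta'$ it follows that
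\begin{align*}
\norm{Q(\beta)-Q(\beta')}_{-1}&\le\norm{q(\beta)-q(\beta')}_{L^2}\\
&\le C(\epsilon+\norm{\beta}_{C^1})\norm{\beta-\beta'}_{L^2}+C\norm{\beta'}_{L^2}\norm{\beta-\beta'}_{C^1}.
\end{align*}
Also, $Q(\beta)$ is a uniformly smooth function of $(\beta,\nabla\beta)$. It vanishes at $\beta=0$, with linearisation $d^*((1-\cos\phi)\beta)$. Taylor's theorem gives the corresponding estimate in $C^{0,\alpha}$, and altogether
\[
\norm{Q(\beta)-Q(\beta')}_{\mathcal Y}\le C\big(\epsilon+\norm{\beta}_{\mathcal X}+\norm{\beta'}_{\mathcal X}\big)\norm{\beta-\beta'}_{\mathcal X}.
\]
By Lemma~\ref{lem:inverse}, for small $\epsilon$ the map $\beta\mapsto(d^*)^{-1}(E+Q(\beta))$ is a contraction on a ball of radius $C\norm{E}_{\mathcal Y}$ in $\mathcal X$. Its fixed point satisfies $\beta^*\Theta=0$, and is smooth by elliptic regularity. The graphs of $s\beta$, $0\le s\le1$, form an exact isotopy of embedded Lagrangians, which extends to a Hamiltonian isotopy.
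\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}, first part]
For $|k|\le KT$, let $L_k$ be the Lagrangian built from the matching datum of Prop.~\ref{prop:matching}. Since $\omega_t$ and $\Omega_t$ determine the Calabi--Yau metric, this metric is $O(T^{-2})$-close to the semi-flat one. Thus Lemma~\ref{lem:approx}(1) supplies the geometric bounds above. The constant length of $\Omega_t$ on Lagrangian planes is bounded above and below, so the rescaling of $\Omega_t$ is harmless.

By Lemma~\ref{lem:approx} and Def.~\ref{def:semiflat}, the volume of $L_k$ is comparable to $T$. The number $\int_{L_k}e^{-\ii\hat\theta_k}\Omega_t$ has real part comparable to $T$, and imaginary part $O(T^{-1})$. So the argument $\hat\theta$ of $\int_{L_k}\Omega_t$ equals $\hat\theta_k+O(T^{-2})$. For this phase,
\[
\int_{L_k}E=0,\qquad E=O(T^{-1}e^{-cr}+T^{-2}).
\]
There are $N=O(T)$ balls $D_a$, and only boundedly many of them meet any unit interval of values of $r$. Hence $\sum_a\sup_{D_a}|E|=O(T^{-1})$, and Lemma~\ref{lem:dual} gives $\norm{E}_{-1}=O(T^{-1/2})$. For large $T$, Prop.~\ref{prop:perturb} produces a special Lagrangian $L_{t,k}$, which is Hamiltonian isotopic to $L_k$ and within distance $O(T^{-1/2})$ of it. This proves statement (1).

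Put $\Pi_k=\int_{L_k}\Omega_{g_t}$. By Lemma~\ref{lem:approx},
\begin{equation}\label{eq:period}
\im \Pi_k=(2\pi)^{n-1}T\ell_t+O(1),\qquad \re \Pi_k=\cot\hat\theta_k\,\im \Pi_k+O(T^{-1}).
\end{equation}
Since $\int_{\TT^n}\Omega_{g_t}=(2\pi)^n$, statement (3) follows from \eqref{eq:quant}.

For (2), work over a regular neighbourhood of $\Gamma$, and cut it at the midpoints of the edges. Both $L_k$ and $L_{k+1}$ cross the cut on $e$ in $w_e$ translates of the same oriented $(n-1)$-torus. By Mayer--Vietoris, $[L_{k+1}]-[L_k]=j[\TT^n]$ in $H_n(M_t,\Z)$ for some integer $j$. As $\Omega_{g_t}$ is closed, $\Pi_{k+1}-\Pi_k=(2\pi)^nj$, so the imaginary parts agree. Now \eqref{eq:period} and \eqref{eq:quant} give
\[
(2\pi)^nj=\frac{2\pi}{T\ell_t}\im \Pi_k+O(T^{-1})=(2\pi)^n+O(T^{-1}).
\]
Hence $j=1$.
\end{proof}

\subsection{Hamiltonian isotopy classes}

Assume now that $\Gamma$ is trivalent with unit weights. For any balanced phases at $v$, let $p_v$ be the centred polynomial with no interior terms. It is a trinomial, so $\{p_v=0\}$ is the preimage of a pair of pants under a finite covering homomorphism $(\C^*)^2\to(\C^*)^2$. These polynomials are therefore all nondegenerate, and up to scale they form a compact family.

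\begin{Def}\label{def:lift}
At each vertex choose balanced phases $\tau_h$, a smooth function $\gamma_v$ on $U_v$, and a number $\lambda_v$ in a fixed compact interval of $(0,\infty)$. On each edge choose any smooth function $\vartheta_e$ that satisfies \eqref{eq:ends} in the balls at its two ends. The union of the truncated vertex models and the cylinders \eqref{eq:cylinder} is a \emph{tropical Lagrangian} over $\Gamma$. Its \emph{degree} is $d=\frac1{2\pi}\sum_e\int_ed\vartheta_e$.
\end{Def}

For $\gamma_v=0$ this is the usual construction by rotated pairs of pants, as in \cite{Mi,MR}. The degree does not depend on how the edges are oriented, because reversing $e$ also changes the sign of $\langle f_e,\theta\rangle$. By \eqref{eq:balance} and $\sum_{h\text{ at }v}f_h=0$, it lies in $\nu_t+\Z$. We enlarge the interval for $\lambda_v$ so that it contains the special choices \eqref{eq:special}. Then $L_k$, built with trinomials, is a tropical Lagrangian of degree $k+\nu_t$.

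\begin{proof}[Proof of Thm.~\ref{thm:main}, second part]
Let $L$ be a tropical Lagrangian of degree $k+\nu_t$.

\emph{Step 1: $L$ is isotopic to $L_k$ through tropical Lagrangians.} The space of vertex data is connected, and any path in it can be accompanied by a path of functions $\vartheta_e$. The degree is constant along such a path. We may therefore assume that $L$ and $L_k$ have the same vertex data. Their functions $\vartheta_e$ then differ by loops in $\R/2\pi\Z$, whose winding numbers $n_e$ sum to zero. Turning two phases at a vertex through $2\pi$ and $-2\pi$ transfers one unit of winding between the two edges. As $\Gamma$ is connected, we can arrange that all $n_e=0$, and then interpolate linearly. Call the resulting isotopy $L^s$, $0\le s\le1$.

\emph{Step 2: the flux of any isotopy of tropical Lagrangians lies in $H^1(\Gamma,\R)\subset H^1(L,\R)$.} Recall that the flux assigns to a loop the symplectic area that it sweeps out. Over $U_v$ we have $\omega=-d(\sum\mu_jd\theta_j)$. We claim that $\sum\mu_jd\theta_j$ is exact on every vertex model.

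This form differs from $\mu_1d\psi_1+\mu_2d\psi_2$ by $T\,d(y\cdot\nabla\gamma_v-\gamma_v)$. On $\{p_v=0\}$, the closed form $\mu_1d\psi_1+\mu_2d\psi_2$ is invariant under the deck transformations, which are translations of $\psi$. It therefore descends to the pair of pants. Its periods around the three punctures vanish by Lemma~\ref{lem:ends}, so it is exact. The truncated model retracts onto the part where $\chi=1$, and the claim follows.

Thus the flux vanishes on every loop in a vertex piece. These pieces, and the tori that separate them, are connected. Step 2 now follows from Mayer--Vietoris.

\emph{Step 3: cancelling the flux.} A cycle $c\in H_1(\Gamma,\R)$ acts on tropical Lagrangians by adding $c_h$ to $\tau_h$ and $c_e$ to $\vartheta_e$, where $c_e=c_h$ for the initial flag $h$ of $e$. Near $v$ this is the translation of $\theta$ by a vector $a_v$ with $\langle a_v,f_h\rangle=c_h$. The velocity of the isotopy $s\mapsto(sc)\cdot L$, contracted with $\omega$, is $d\langle a_v,\mu\rangle$ on the vertex piece. Along $e$ it is $Tc_e$ times the differential of the edge parameter. Up to an overall sign, the flux of this isotopy is therefore
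\[
\mathcal Q(c):\ c'\longmapsto T\sum_el_e\,c_e\,c'_e,\qquad c'\in H_1(\Gamma,\R),
\]
whatever the initial tropical Lagrangian. This is $T$ times the positive definite pairing that defines the tropical Jacobian \cite{MZ}. So $\mathcal Q:H_1(\Gamma,\R)\to H^1(\Gamma,\R)$ is invertible.

Choose $c(s)$ so that its flux cancels that of the isotopy from $L^0$ to $L^s$. Since flux is invariant under homotopy with fixed endpoints, the isotopy $c(s)\cdot L^s$ has zero flux up to every time $s$. It is thus an exact isotopy of embedded Lagrangians, and extends to a Hamiltonian isotopy from $L$ to $c(1)\cdot L_k$.

The action of $c(1)$ preserves \eqref{eq:edge}, \eqref{eq:balance} and \eqref{eq:match}. Hence $c(1)\cdot L_k$ is built from another matching datum of phase $\hat\theta_k$, with polynomials in the compact family of trinomials. By the first part of the proof, it is Hamiltonian isotopic to a special Lagrangian.
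\end{proof}

\section{Calabi--Yau hypersurfaces}\label{sec:hyper}

We return to the family $X_t\subset\mathbb P^{n+1}$. Let $d^c=\ii(\bar\partial-\partial)$. We normalise the Ricci-flat form as $\omega_t=T\,dd^c\Phi_t$, where $\Phi_t$ is a function on the punctured affine cone over $X_t$ with $\Phi_t(aZ)=\Phi_t(Z)+\log|a|$. We write $O(T^{-\infty})$ for a quantity that is $O(T^{-m})$ for every $m$.

\subsection{The limiting potential}

Put $\check B=-B$, $\check B_i=-B_i$ and $\check B^j=-B^j$. Thus $x_i=0$ is the unique largest coordinate on $\check B_i$, and $x_j$ is the unique smallest coordinate on $\check B^j$. Let $x(Z)=T^{-1}(\log|Z_k|)_{k\in I}$. We use the following known results, rescaled from $\mathcal O(n+2)$ to $\mathcal O(1)$.

\begin{thm}\label{thm:input}
There is a continuous permutation-invariant function $u$ on $B$ such that the function $\Psi(x)=\max_{y\in B}(\langle x,y\rangle-u(y))$ on $\R^I$ has the following properties.
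\begin{enumerate}
\item After adding suitable constants to $\Phi_t$, the function $T^{-1}\Phi_t(Z)-\Psi(x(Z))$ tends to zero uniformly on $X_t\cap\{\prod Z_k\ne0\}$.
\item For $x\in\check B$ the maximum is attained at a single point $y(x)$. This defines a homeomorphism $\check B\to B$ that takes $\check B_i$ onto $B^i$ and $\check B^j$ onto $B_j$. For $i\ne j$, the function $\Psi_{ij}=\Psi-x_i$ on $\check B_i\cup\check B^j$ is smooth in the coordinates $(x_k-x_i)_{k\ne i,j}$. Its gradient is $(y_k-y_j)_{k\ne i,j}$, and its Hessian is positive definite with constant determinant.
\end{enumerate}
\end{thm}

Part (1) combines two results. Li \cite[Thm.~1.2]{Li25} proves that the Calabi--Yau potentials converge, in the $C^0$ hybrid topology, to the non-archimedean Calabi--Yau metric. Hultgren--Jonsson--Mazzon--McCleerey \cite[Thms.~A and B]{HJMM} identify that metric with the restriction of the toric metric defined by $\Psi$. Part (2) is due to \cite{AH} and \cite[Thms.~A and B, \S3]{AHJMM}. The Legendre transforms of the $\Psi_{ij}$ define the Hessian metric $g$ on $B^\circ$.

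\subsection{Semi-flat structure of the Ricci-flat metric}

\begin{prop}\label{prop:semiflat}
Let $\Gamma\subset B^\circ$ be a compact graph. With $\Omega_t$ suitably normalised, the family $X_t$ is asymptotically semi-flat over a neighbourhood $(U,g)$ of $\Gamma$, with error $O(T^{-\infty})$.
\end{prop}

\begin{proof}
Cover $\Gamma$ by finitely many small contractible open sets $U_a$, each relatively compact in some $B^i$ or $B_j$. As $\Gamma$ is a graph, we can arrange that there are no triple intersections and that the nonempty double intersections are contractible. We shrink these sets slightly whenever necessary. Assign to $U_a$ a pair $i\ne j$ with $U_a\Subset B^i$ or $U_a\Subset B_j$. Let $W_a\subset\check B$ correspond to a slightly larger open set. Steps 1 and 2 follow the method of \cite{Li22}.

\emph{Step 1: holomorphic charts.} Put $z_k=Z_k/Z_i$ for $k\ne i,j$. Consider the points $z$ such that $T^{-1}\log|z_k|=x_k-x_i$ for some $x\in W_a$. We may scale $Z$ so that $|Z_k|=e^{Tx_k}\le1$ for $k\ne j$. The equation of $X_t$ becomes
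\[
Z_j=\varepsilon P(Z),\qquad \varepsilon=-t\Big/\prod_{k\ne j}Z_k,\qquad |\varepsilon|=e^{Tx_j}\le e^{-cT}.
\]
It has a unique solution with $|Z_j|\le1$. This solution is holomorphic in $z$ and satisfies $|Z_j|\le C|\varepsilon|$. So $z$ is a chart on $X_t$, in which the residue volume form is $\pm(1-\varepsilon\,\partial_jP)^{-1}\bigwedge d\log z_k$. Put $\zeta=\theta+\ii\,\xi=\ii\log z$. After normalising $\Omega_t$ and ordering the coordinates in each chart,
\begin{equation}\label{eq:residue}
\Omega_t=(1+O(e^{-cT}))\,d\zeta_1\wedge\dots\wedge d\zeta_n .
\end{equation}

Over a compact subset of a facet $\check B_l$, all coordinates other than $Z_l$ are exponentially small. If $a_l\neq0$ is the coefficient of $Z_l^{n+2}$ in $P$, then
\begin{equation}\label{eq:monomial}
Z_0\cdots Z_{n+1}=-a_lt\,Z_l^{n+2}\,(1+O(e^{-cT}))
\end{equation}
there, and so $x(Z)=x+O(1/T)$. Over $\check B^j$ we only know that $x_k(Z)=x_k$ for $k\ne j$, and that $x_j(Z)\le x_j+O(1/T)$. However, $\Psi$ does not depend on $x_j$ as long as $x_j$ is the smallest coordinate. Indeed, by the symmetry of $u$ the maximum is then attained at a point with $y_j=0$. In either case, Thm.~\ref{thm:input} shows that the local potential $\varphi_a=T(\Phi_t-\log|Z_i|)$ satisfies
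\begin{equation}\label{eq:C0}
T^{-2}\varphi_a-\Psi_{ij}(\xi/T)\to0\quad\text{uniformly}.
\end{equation}

Note also that in every chart, $x$ is recovered from $Z$ up to $O(1/T)$ by the same rule. Scale $Z$ so that $\max|Z_k|=1$, and adjust a smallest entry of $x(Z)$ to make the sum equal to $-1$.

\emph{Step 2: approximate torus invariance.} On the universal cover of the chart, consider $\tilde\varphi(w)=T^{-2}\varphi_a(Tw)$ with $w=\zeta/T$. By \eqref{eq:residue},
\[
\det(\tilde\varphi_{k\bar l})=C_t\,(1+O(e^{-cT})),
\]
where the error is small with all its $w$-derivatives. The Monge--Amp\`ere operator is weakly continuous under uniform convergence. So \eqref{eq:C0} implies that $C_t$ tends to the corresponding positive constant for $\Psi_{ij}(\im w)$.

We now apply Savin's theorem \cite{Sa}, in the form given in \cite[\S2.5]{Li22}. It states that a solution of the complex Monge--Amp\`ere equation on a ball, which is $C^0$-close to a given smooth nondegenerate solution and has a $C^{m-2,\alpha}$-close right hand side, is $C^{m,\alpha}$-close to it on the half ball. Hence $\tilde\varphi\to\Psi_{ij}(\im w)$ in every $C^m$, uniformly in $\re w$.

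The function $\tilde\varphi$ is thus bounded in every $C^m$, and has period $2\pi/T$ in $\re w$. By Fourier expansion, it differs by $O(T^{-\infty})$ from its average $\Psi_{a,t}(\im w)$ over $\re w$. Let $u_{a,t}$ be the Legendre transform of $\Psi_{a,t}$, so that $D^2u_{a,t}\to g$ smoothly. The substitution $\xi=T\nabla u_{a,t}(y)$ defines an embedding $\iota_a:U_a\times\TT^n\to X_t$ with
\begin{equation}\label{eq:localsf}
\iota_a^*d^c\varphi_a=-\sum\mu_k\,d\theta_k+O(T^{-\infty}),\qquad \iota_a^*\Omega_t=\Omega_{D^2u_{a,t}}+O(T^{-\infty}).
\end{equation}

\emph{Step 3: patching.} Consider two overlapping charts with indices $(i,j)$ and $(i',j')$, and mark the second by primes. If $j=j'$, the change from $z$ to $z'$ is monomial. If $j\ne j'$, the overlap lies in a facet. Then \eqref{eq:monomial} shows that the change is monomial up to constant factors and factors $1+O(e^{-cT})$. In the same sense, $Z_i/Z_{i'}$ is a monomial $z'^{\,m}$. Thus
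\begin{gather*}
\zeta'=(A^\top)^{-1}\zeta+\text{const}+O(T^{-\infty}),\\
\varphi'-\varphi=T\log|Z_i/Z_{i'}|=T\langle m,\xi'\rangle+\text{const}+O(T^{-\infty}).
\end{gather*}
Here $A$ and $m$ are integral and independent of $t$, and $\det A=1$ by \eqref{eq:residue}. Differentiating gives $\mu'=A\mu+Tm+O(T^{-\infty})$. Dividing by $T$ and passing to the limit shows that $y'=Ay+m$ is the transition map of $B^\circ$.

Define $M_t$ over $U=\bigcup U_a$ by \eqref{eq:transition}, taking for $b$ the real part of the constant in $\zeta'$. There are no triple intersections, so there is no cocycle condition. On each overlap, the two maps $\iota_a$ differ by $O(T^{-\infty})$. Interpolating with a cutoff function of $y$ gives a local diffeomorphism $\iota:M_t\to X_t$ that still satisfies \eqref{eq:localsf}.

This map is injective. By the last observation of Step 1, two points with the same image lie over points of $U$ at distance $o(1)$. They therefore lie in a single chart, where $\iota$ is a $C^1$-small perturbation of $\iota_a$.

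On overlaps, the functions $u_{a,t}$ agree up to affine functions and errors $O(T^{-\infty})$. Cutting off these errors gives a Hessian metric $g_t\to g$ with $\iota^*\Omega_t=\Omega_{g_t}+O(T^{-\infty})$.

\emph{Step 4: the symplectic form.} The $1$-forms $\eta_a=\iota^*d^c\varphi_a+\sum\mu_kd\theta_k$ are $O(T^{-\infty})$, and $d\eta_a=\iota^*\omega_t-\omega$. On an overlap,
\[
\eta'-\eta=T\,\iota^*d\arg(Z_i/Z_{i'})+T\langle m,d\theta'\rangle .
\]
The function $Z_i/Z_{i'}$ has the same winding numbers as $z'^{\,m}$, and $\arg z'=-\theta'$. So this closed form has no periods. The overlap has diameter $O(T)$, and hence $\eta'-\eta$ has a primitive of size $O(T^{-\infty})$. Cutting off these primitives gives a global $1$-form $\eta=O(T^{-\infty})$ with $d\eta=\iota^*\omega_t-\omega$. Over a slightly smaller $U$, Moser's flow now changes $\iota$ by $O(T^{-\infty})$ into an embedding $\iota_t$ with $\iota_t^*\omega_t=\omega$.
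\end{proof}

Theorems~\ref{thm:tropical} and~\ref{thm:TY} follow from Prop.~\ref{prop:semiflat} and Thm.~\ref{thm:main}.

\subsection{Compact tropical curves}

The following curve is a tropical analogue of a plane section of the mirror hypersurface.

\begin{prop}\label{prop:example}
For every $n\ge2$ there is a compact trivalent tropical curve $\Gamma_0\subset B^\circ$ with unit weights. It has $(n+2)(n-1)$ vertices, all with unimodular triangles $\Delta_v$. Its genus is $\binom{n+1}2$, and $\ell(\Gamma_0)=n+2$.
\end{prop}

\begin{proof}
The map $y\mapsto(y_k)_{k\ne i}$ identifies $B^i$, with its integral affine structure, with a convex neighbourhood of $0$ in $\R^{I\setminus i}/\R(1,\dots,1)$. Let $e_k$ denote the coordinate vectors. For small $\epsilon>0$ put
\[
P_i(s)=\epsilon\big(\min(i,k)+\min(s,k)+k\big)_{k\ne i}.
\]
Take the path $P_i(s)$, with $s$ running from the least to the greatest element of $I\setminus i$. For each $j\in I\setminus i$ attach to it the ray $P_i(j)+\R_{\ge0}e_j$. The result is a tropical line, which is an embedded tree. For the least and the greatest $j$, the ray is the straight continuation of the path. For each of the other $n-1$ values of $j$ we get a vertex with outgoing directions
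\[
e_j,\qquad \sum_{k>j,\,k\ne i}e_k,\qquad -\sum_{k\ge j,\,k\ne i}e_k .
\]
These sum to zero and generate a saturated lattice of rank two.

Follow the $j$-th ray of the $i$-th tree until $y_j$ exceeds all the $y_k$ with $k\neq i,j$. From then on it lies on the segment
\[
y_k=\epsilon(q_k-q_{k_0})\quad(k\ne i,j),\qquad q_k=\min(i,k)+\min(j,k)+k,
\]
where $k_0=\min(I\setminus\{i,j\})$. Since $q_k$ is strictly increasing in $k$, the interior of this segment lies in the open facet $B_{k_0}$. The formula is symmetric in $i$ and $j$. So this ray joins the $i$-th ray of the $j$-th tree to form a single straight edge in $B^\circ$. These edges are disjoint for small $\epsilon$. The resulting curve $\Gamma_0$ is the complete graph on $n+2$ vertices, with each vertex replaced by a tree. This gives the genus and the number of vertices.

To compute the length, cut each joining edge at the point $y^{ij}$ where $y_i=y_j$. Let $x\in\check B$ correspond to $y\in B^i$, so that $x_i=0$ and $\sum x_k=-1$. By Thm.~\ref{thm:input}(2), along an edge in $B^i$ with direction $f=(f_k)_{k\neq i}$ we have
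\[
g(f,f)\,ds=d\,\Xi(f),\qquad \Xi(f)=\sum_{k\ne i}\Big(x_k+\frac1{n+1}\Big)f_k .
\]
Since $\Xi$ is linear in $f$, the boundary terms at the vertices cancel by balancing. The $i$-th tree therefore contributes $\sum_{j\ne i}\Xi(e_j)|_{y^{ij}}$. The point $y^{ij}$ lies in the closure of $B^j$, so $x_j=0$ there. Thus each tree contributes $1$, and $\ell(\Gamma_0)=n+2$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:quintic}]
For $n=3$ the curve $\Gamma_0$ has $10$ vertices and $15$ edges. Give every edge the weight $w$, so that $\ell=5w$, and apply Thm.~\ref{thm:tropical}. The special Lagrangians are assembled from connected pieces according to the graph $G$. Hence $b_1\ge b_1(G)=15w-9$. For $w=1$ each piece is the product of a pair of pants with a circle.
\end{proof}

\end{document}
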